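\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{ques}[thrm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\sqrt{-1}}

\title{Intersection numbers of nef classes and the Kodaira problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that finitely many intersection numbers of nef $(1,1)$-classes can prevent a compact K\"ahler manifold from being projective. In every dimension $n\geq 7$ we construct a volume polynomial which is attained on a compact K\"ahler manifold but on no projective manifold. This is a numerical counterpart of Voisin's solution of the Kodaira problem, with no hypothesis on the topology. In every dimension $n\geq 3$ we also construct nef classes on a projective manifold whose volume polynomial is not attained by nef $\R$-divisors on any complex projective variety. The proofs recover effective divisors, fibrations and holomorphic one-forms from equality cases of the Khovanskii--Teissier inequalities and the Hodge--Riemann relations.
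\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mixed volumes of convex bodies, intersection numbers of nef divisors, and intersection numbers of nef classes on compact K\"ahler manifolds obey very similar laws. Lehmann and Xiao \cite{LX17} developed this dictionary and asked how far it can be made literal. On the complex side, the transcendental and algebraic theories have kept pace with each other. The reverse Khovanskii--Teissier inequality of \cite{LX17} has an algebraic version \cite{JL23}, the correlation inequalities of Huh, Micha{\l}ek, Wang and Xiao \cite{HMWX} hold in both settings, and so do the Morse inequality and the duality of cones \cite{WN19,Tos26}. It is therefore natural to ask whether K\"ahler geometry produces any intersection numbers that projective geometry does not.

In this paper we show that it does. The \emph{volume polynomial} of nef classes $\alpha_1,\dots,\alpha_m$ on a compact K\"ahler manifold of dimension $n$ is
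\[
f_\alpha(t)=(t_1\alpha_1+\dots+t_m\alpha_m)^n .
\]
A \emph{realization} of $\alpha$ is a compact K\"ahler manifold $Y$ of dimension $n$, together with nef classes $\beta_1,\dots,\beta_m$ such that $f_\beta$ is a positive multiple of $f_\alpha$. A \emph{cover} of $Y$ is a compact K\"ahler manifold with a generically finite surjective holomorphic map to $Y$.

\begin{thrm}\label{thm:A}
For every $n\geq 7$ there are nef classes $\alpha_1,\dots,\alpha_m$ on a compact K\"ahler manifold of dimension $n$ which have no realization on a projective manifold.

More precisely, there is a two-dimensional complex torus $T$ without nonconstant meromorphic functions such that every realization has a cover mapping onto $T\times T$ or onto its complex conjugate.
\end{thrm}

The classes $\beta_i$ in this statement are allowed to be transcendental. If they are required to be divisor classes, the phenomenon already occurs for projective threefolds.

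\begin{thrm}\label{thm:B}
For every $n\geq 3$ there are nef $(1,1)$-classes $\alpha_1,\dots,\alpha_m$ on a projective manifold of dimension $n$ such that no positive multiple of $f_\alpha$ is the volume polynomial of nef $\R$-Cartier divisors on a complex projective variety.
\end{thrm}

The closest earlier result is Voisin's theorem \cite{Voi04} that certain blow-ups of $T\times T$ do not have the cohomology ring of a projective manifold. We use her torus and her configuration of four subtori. In her theorem the whole cohomology ring is prescribed. Here we know only the top intersection form on a real subspace of $H^{1,1}(Y)$, and that some of its elements are nef. The Betti numbers of $Y$ are arbitrary, no rational structure is given, and it is not even given that $H^1(Y)\neq 0$. The geometry has to be rebuilt from the numbers, in the following stages.

\begin{center}
\begin{tabular}{c|c|c}
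 & Numerical input & Geometric output\\ \hline
Section \ref{sec:cap} & equality in Minkowski's quadratic inequality & effective divisors\\ \hline
Section \ref{sec:fib} & chains of such equalities & maps to elliptic curves\\ \hline
Section \ref{sec:forms} & equality in the Hodge--Riemann relations & holomorphic one-forms\\ \hline
Sections \ref{sec:cm}, \ref{sec:tori} & all of the above & rational Hodge structures
\end{tabular}
\end{center}

Realization problems for volume polynomials are studied in \cite{HHMWW,GHMSW} and surveyed in \cite{Huh26}. In degree two, every Lorentzian polynomial with rational coefficients is attained, up to a multiple, by divisors \cite{HHMWW}. These papers and \cite{HMWX} also consider limits of volume polynomials. Our theorems concern exact realizations. They show that strict inequalities and equality cases cannot in general be transferred from projective to K\"ahler manifolds, but they do not settle the corresponding question for limits.

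\begin{ques}\label{ques}
Are the polynomials of Theorems \ref{thm:A} and \ref{thm:B} limits of volume polynomials of nef $\R$-divisors on complex projective varieties?
\end{ques}

\section{Preliminaries}

\subsection{Positive classes}

Manifolds are connected. Let $Y$ be a compact K\"ahler manifold of dimension $n\geq2$ and let $\omega$ be a K\"ahler class. A nef class $H$ with $H^n>0$ is big \cite{DP04}, so $CH-\omega$ is pseudo-effective for some $C>0$. A product $\Pi$ of $p$ nef classes contains a closed positive current, of mass $\Pi\omega^{n-p}\leq C^{n-p}\,\Pi H^{n-p}$. Hence, for $H$ big and nef,
\begin{equation}\label{eq:van}
\Pi\, H^{n-p}=0\quad\Longleftrightarrow\quad \Pi=0\ \text{ in } H^{2p}(Y,\R).
\end{equation}

If $\Pi$ is a product of $n-2$ nef classes, the form $Q(\gamma,\delta)=\gamma\delta\Pi$ on $H^{1,1}(Y,\R)$ has at most one positive eigenvalue (see \cite{DN06}). We refer to the following consequences as the \emph{Hodge index theorem}.
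\begin{itemize}
\item If $Q(a,a)\geq0$ and $Q(a,\cdot)\neq0$, then $Q$ is negative semidefinite on $a^\perp$.
\item If $Q(a,a)>0$, then every isotropic vector of $a^\perp$ lies in $\ker Q$.
\item If $\Pi=\omega^{n-2}$, then $\ker Q=0$ and two orthogonal isotropic vectors are proportional.
\end{itemize}
Note that for a semidefinite form, every vector has an orthogonal projection (possibly not unique) to every subspace.

We write $\Pi\equiv\Pi'$ if the two classes have the same intersection numbers with all products of $(1,1)$-classes.

\begin{lem}\label{lem:prop}
Let $\Pi$ be a product of $p\leq n-2$ nef classes. Let $a,b$ be nef classes with $a^2\Pi=ab\Pi=b^2\Pi=0$ and $a\Pi\neq0$. Then $b\Pi\equiv\lambda a\Pi$ for some $\lambda\geq0$.
\end{lem}

\begin{proof}
For K\"ahler classes $\omega_1,\dots,\omega_r$ with $r=n-p-1$, let $\lambda$ be the ratio of $b\Pi\omega_1\cdots\omega_r$ to $a\Pi\omega_1\cdots\omega_r$. For the form attached to $\Pi\omega_2\cdots\omega_r$, the class $b-\lambda a$ is isotropic and orthogonal to the positive vector $\omega_1$. It therefore lies in the kernel. Thus $\lambda$ does not depend on $\omega_1$, and by symmetry it depends on none of the $\omega_i$. Since K\"ahler classes span $H^{1,1}(Y,\R)$, the lemma follows.
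\end{proof}

\subsection{Classes of holomorphic one-forms}

For holomorphic one-forms $a,b$ we let $[a]$ be the class of $\ii\,a\wedge\bar a$, and $[a,b]$ the class of $\ii\,(a\wedge\bar b+b\wedge\bar a)$. Thus $[a+b]=[a]+[a,b]+[b]$. The class $[a]$ is nef, and $[a_1]\cdots[a_p]=0$ if and only if $a_1\wedge\dots\wedge a_p=0$. Expanding the products gives
\begin{equation}\label{eq:id}
[a]\,[a,b]=0,\qquad [a,b]^2=-2[a][b],\qquad [a,c]\,[b,d]\,[c,d]=[a,b]\,[c]\,[d].
\end{equation}

\subsection{Realizations}

From now on $n\geq3$ and
\[
X_0=B\times Z,
\]
where $B$ is a smooth projective threefold and $Z$ is a compact K\"ahler manifold of dimension $n-3$. We fix a K\"ahler class $H$ on $X_0$ and omit pull-backs from the notation. A \emph{system} is a finite list of nef classes on a smooth projective modification $X\to X_0$, which contains $H$ and whose span contains $H^{1,1}(X_0,\R)$. The manifold $X$ is K\"ahler, and it is projective if $Z$ is.

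\begin{lem}
Let $(Y,\beta)$ be a realization of a system $\alpha$. Then $\alpha_i\mapsto\beta_i$ extends to a linear map $\rho$ on the span of the $\alpha_i$.
\end{lem}

\begin{proof}
Suppose that $\sum t_i\alpha_i=0$. For small $\varepsilon>0$, the classes $b=\sum\beta_i$ and $b'=\sum(1+\varepsilon t_i)\beta_i$ are nef, and the numbers $b^kb'^{\,n-k}$ are all equal and positive. Two big and nef classes which give equality in all the Khovanskii--Teissier inequalities are proportional \cite{FX}. Hence $b=b'$.
\end{proof}

The map $\rho$ multiplies all intersection numbers by the same positive constant. We write $H$ also for the big and nef class $\rho(H)$. By \eqref{eq:van}, a product of members of the system vanishes if and only if the product of their images does.

\begin{defn}
A property of realizations is \emph{forced} if there is a system each of whose realizations has a cover with this property. A cover is regarded as a realization by pulling back the classes.
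\end{defn}

Every property considered below persists on further covers, and finitely many systems can be united on a common modification. So a finite conjunction of forced properties is forced. In proofs we \emph{adjoin} finitely many nef classes to the system as they are needed; these never depend on the realization. Finally, a cover of a projective manifold is K\"ahler and Moishezon, hence projective.

\section{Cap bodies and effective divisors}\label{sec:cap}

We begin with the convex geometry model. Let $K,L\subset\R^3$ be convex bodies with non-empty interior such that $V(K,K,K)=V(K,K,L)=V(K,L,L)$. By a theorem of Bol \cite{Bol43}, $K$ is a cap body of a translate of $L$. In particular $h_K-h_L$ is nonnegative up to a linear function. In complex geometry the same equalities produce an actual divisor.

\begin{prop}\label{prop:cap}
Let $Y$ be a compact K\"ahler manifold of dimension $n\geq 3$. Let $M$ be big and nef, and let $\gamma$ be a class such that $M-\gamma$ is nef and
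\[
M^{n-1}\gamma=M^{n-2}\gamma^2=0 .
\]
Then $\gamma$ is the class of an effective $\R$-divisor.
\end{prop}

The claim at the start of the proof is an instance of the description of Lefschetz kernels by prime divisors developed by Hu and Xiao \cite{HX} (see also \cite{Hu26}), following Shenfeld and van Handel \cite{SvH23}. We include an argument in the form we need.

\begin{proof}
The conclusion can be pushed forward by a modification. So we may assume that $M=\omega+\sum_j d_jG_j$, with $\omega$ K\"ahler, $d_j>0$ and $G_j$ prime divisors \cite{DP04}. For $0\leq k\leq n-2$ let $Q_k$ be the form attached to $M^k\omega^{n-2-k}$; it satisfies $Q_k(M,M)>0$. For a prime divisor $G$, let $\nu(G)$ be the largest $k$ with $M^k\omega^{n-1-k}G>0$. If $\nu(G)<k$ then $G\in\ker Q_k$, because $Q_k(G,\cdot)$ is nonnegative on the K\"ahler cone and vanishes at $\omega$.

We claim that $\ker Q_k$ is spanned by prime divisors with $\nu<k$. This is clear for $k=0$. Let $k\geq1$, let $\delta\in\ker Q_k$, and put $J=\{j:\nu(G_j)<k\}$. The space $\ker Q_k$ is $Q_{k-1}$-orthogonal to $M$, so $Q_{k-1}$ is negative semidefinite on it. After subtracting a combination of the $G_j$ with $j\in J$, we may assume that $Q_{k-1}(\delta,G_j)=0$ for all $j\in J$. We have
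\[
0=Q_k(\delta,\delta)=Q_{k-1}(\delta,\delta)+\sum_j d_j\,q_j(\delta,\delta),\qquad q_j(a,b):=ab\,M^{k-1}\omega^{n-2-k}G_j .
\]
If $j\notin J$, then $q_j(\delta,M)=Q_k(\delta,G_j)=0$ and $q_j(M,\omega)>0$. If $j\in J$, then $q_j(\delta,\omega)=0$, and either $q_j(\omega,\omega)>0$ or $q_j=0$. In every case the Hodge index theorem on a resolution of $G_j$ gives $q_j(\delta,\delta)\leq0$. Hence $Q_{k-1}(\delta,\delta)=0$, so $\delta\in\ker Q_{k-1}$. The claim follows by induction.

The hypothesis and the Hodge index theorem give $\gamma\in\ker Q_{n-2}$. Thus $\gamma=D_+-D_-$, where $D_\pm$ are effective without common components, and all components have $\nu\leq n-3$. Suppose that $D_-\neq0$, and let $k$ be the largest value of $\nu$ on its components. Then $Q_k(M,D_-)=0$ and $Q_k(\omega,D_-)>0$, so $Q_k(D_-,D_-)<0$. This gives the contradiction
\[
0\leq Q_k(M-\gamma,D_-)=-Q_k(D_+,D_-)+Q_k(D_-,D_-)<0.\qedhere
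\]
\end{proof}

\section{Fibrations and elliptic curves}\label{sec:fib}

A nef class of square zero need not come from a fibration, as one sees on an abelian surface. In this section we show that finitely many auxiliary classes remove this ambiguity.

\subsection{Disjoint divisors}

We use a theorem of Totaro \cite{Tot00}, in the form proved by Pereira \cite{Per06}: \emph{if three pairwise disjoint connected effective divisors on a compact complex manifold have classes on one line in $H^2(\cdot,\R)$, then a holomorphic map onto a curve contracts each of them to a point.}

\begin{prop}\label{prop:fib}
Let $F$ be the class of a fiber of a morphism from $B$ onto a smooth curve. It is forced that $\rho(F)$ is a positive multiple of the fiber class of a holomorphic map from $Y$ onto a curve.
\end{prop}

\begin{proof}
We first write fibers as sums of classes to which Proposition \ref{prop:cap} applies. Let $D_1,D_2,D_3$ be distinct fibers. Choose a divisor $A$ on $B$ such that $A-\sum_{a\in S}D_a$ is very ample for each $S\subseteq\{1,2,3\}$, and choose general sections $g_1,g_2,g_3$ of $A$. Consider the ideals
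\[
I_{a,k}=I_{D_a}+(g_1,\dots,g_k),\qquad 0\leq k\leq3 .
\]
On a modification of $B$ they become $\mathcal O(-R_{a,k})$, with $R_{a,0}=D_a$ and $R_{a,3}=0$. The divisors $M_{a,k}=A-R_{a,k}$ are base point free and big. For $1\le k\le 3$ put
\[
\Gamma_{a,k}=R_{a,k-1}-R_{a,k}=M_{a,k}-M_{a,k-1}.
\]
Along the support of this effective divisor, $g_k$ generates $\mathcal O(A-R_{a,k})$, by Nakayama's lemma. Hence $M_{a,k}\Gamma_{a,k}=0$. For $a\neq b$ the divisor
\[
N_{ab}=M_{a,1}+M_{b,1}-A
\]
is also base point free, since $I_{a,1}I_{b,1}=I_{D_a+D_b}+(g_1)$. Let $\omega_Z$ be a K\"ahler class on $Z$ (zero if $Z$ is a point). Adjoin $F$, $A$, $\omega_Z$, the $M_{a,k}$ and the $N_{ab}$.

The class $M_{a,k}+\omega_Z$ is big and nef, and $(M_{a,k}+\omega_Z)^{n-2}\Gamma_{a,k}=0$ because $\dim Z=n-3$. By Proposition \ref{prop:cap}, $\rho(\Gamma_{a,k})$ is the class of an effective $\R$-divisor $\Gamma'_{a,k}$. Each divisor $D'_a=\sum_k\Gamma'_{a,k}$ then has class $\rho(F)$.

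Next we show that these three divisors are distinct in a strong sense. Choose a component $G_a$ of $D'_a$ with $\rho(A)H^{n-2}G_a>0$, and suppose that it is also a component of $D'_b$ for some $b\neq a$. For $k\geq2$ the divisors $\Gamma_{a,k}$ and $\Gamma_{b,k}$ are exceptional over $X_0$, so they have degree zero against $AH^{n-2}$. Hence $G_a$ is a component of both $\Gamma'_{a,1}$ and $\Gamma'_{b,1}$. It follows that $\rho(M_{a,1})H^{n-2}G_a=\rho(M_{b,1})H^{n-2}G_a=0$. Then $\rho(N_{ab})H^{n-2}G_a<0$, which contradicts nefness.

Let $\Sigma$ be the support of $D'_1+D'_2+D'_3$. Since $\rho(F)$ is nef of square zero, every irreducible component $G$ of $\Sigma$ satisfies $\rho(F)\,G=0$ in $H^4(Y,\R)$, by \eqref{eq:van} on a resolution of $G$. So $G$ is either a component of $D'_b$ or disjoint from it. Therefore the support of each $D'_b$ is a union of connected components of $\Sigma$, and the connected components $\Sigma_a\supseteq G_a$ are pairwise distinct.

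For a divisor $P$ supported on $\Sigma_a$, the conditions $P\cdot G=0$ in $H^4$, for all components $G\subseteq\Sigma_a$, are rational linear equations. The part of $D'_a$ on $\Sigma_a$ is a solution with positive coefficients. So there is a solution $P_a$ with positive integer coefficients. As $P_a^2=P_a\,\rho(F)=0$, its class is proportional to $\rho(F)$. The theorem of Totaro and Pereira gives a map onto a curve contracting the $P_a$. Its fiber class is proportional to $P_1$ by the Hodge index theorem.
\end{proof}

\subsection{Group configurations}

We need Hrushovski's group configuration theorem, which Evans and Hrushovski used to rigidify algebraic matroids.

\begin{thrm}[see \cite{EH91}, Section 2]\label{thm:gc}
Let $K$ be an algebraically closed extension of $\C$. Let $t_{ij}\in K$ for $0\leq i<j\leq3$. Assume that a set of these elements is algebraically independent over $\C$ exactly when the corresponding edges of the complete graph on $\{0,1,2,3\}$ contain no cycle. Then there are a connected one-dimensional algebraic group $\mathbb G$ over $\C$ and points $u_0=0,u_1,u_2,u_3\in\mathbb G(K)$ such that $\C(t_{ij})$ and $\C(u_i-u_j)$ have the same algebraic closure for all $i<j$.
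\end{thrm}

Suppose now that we are given an elliptic curve $E$ and a surjective morphism
\[
(z_1,z_2,z_3):B\to E^3 .
\]
Let $dz_i$ be the pull-back by $z_i$ of a fixed nonzero holomorphic form on $E$, and put $z_0=0$.

\begin{prop}\label{prop:ell}
The following is forced. There are an elliptic curve $E'$, a holomorphic one-form $\eta$ on $E'$, and holomorphic maps $u_1,u_2,u_3:Y\to E'$ such that the forms $\eta_i=u_i^*\eta$ satisfy
\[
\rho[dz_i]=[\eta_i],\qquad \rho[dz_i,dz_j]=[\eta_i,\eta_j].
\]
\end{prop}

\begin{proof}
Put $F_{ij}=\rho[dz_i-dz_j]$. By Proposition \ref{prop:fib}, applied to the maps $z_i-z_j$, there are holomorphic maps $t_{ij}:Y\to\PP^1$ with fiber classes proportional to $F_{ij}$. A set of the $t_{ij}$ is algebraically independent exactly when the product of the corresponding $F_{ij}$ is nonzero. This can be tested on $X_0$, so Theorem \ref{thm:gc} applies.

Let $B_0$ be the image of $Y$ in $(\PP^1)^6$. Choose a smooth projective $B_1$, generically finite over $B_0$, on which all the $u_i-u_j$ are morphisms to the smooth completion of $\mathbb G$. Replace $Y$ by a resolution of a component of $Y\times_{B_0}B_1$ dominating $Y$. Now $F_{ij}$ is a positive multiple of the fiber class of $u_i-u_j$.

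Adjoin $[dz_1+dz_2]$, so that $2F_{01}+2F_{02}-F_{12}$ is nef. Suppose that $\mathbb G$ is the additive or the multiplicative group. Then the image of $(u_1,u_2,u_1-u_2):Y\to(\PP^1)^3$ contains the line $\{(\infty,\infty)\}\times\PP^1$. So there is an irreducible subvariety of $Y$ on which $u_1$ and $u_2$ are constant but $u_1-u_2$ is not. On it the class $2F_{01}+2F_{02}-F_{12}$ has negative degree, which is impossible. Thus $\mathbb G$ is an elliptic curve $E'$.

Choose $\eta\neq0$ and write $F_{ij}=c_{ij}[\eta_i-\eta_j]$, where $\eta_0=0$ and $c_{ij}>0$. The product of the $[\eta_i-\eta_j]$ over a spanning tree does not depend on the tree, and neither does the product of the $[dz_i-dz_j]$. Intersecting with $H^{n-3}$, we see that the same holds for the product of the $c_{ij}$. Hence all the $c_{ij}$ are equal, and rescaling $\eta$ makes them equal to $1$.
\end{proof}

\section{Hodge--Riemann relations and holomorphic one-forms}\label{sec:forms}

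In this section we use the forms $\eta_i$ to produce further one-forms on $Y$, including forms which do not come from maps to curves. The source of these forms is a division property.

\begin{lem}\label{lem:div}
Let $\eta\neq0$ be a holomorphic one-form on a compact K\"ahler manifold $Y$ of dimension $n\geq3$. Let $U\in H^{1,1}(Y,\R)$ satisfy $U[\eta]=0$. Then there is a holomorphic one-form $\theta$ such that $U'=U-[\theta,\eta]$ satisfies $U'\eta=U'\bar\eta=0$ in $H^3(Y,\C)$.
\end{lem}

\begin{proof}
Fix a K\"ahler class $\omega$. The form attached to $\omega^{n-2}$ is negative semidefinite on $[\eta]^\perp$. This space contains $U$ and all the classes $[\psi,\eta]$. So we can choose $\theta$ such that $U'$ is orthogonal to $[\psi,\eta]$ for every holomorphic one-form $\psi$. Using both $\psi$ and $\ii\,\psi$, we get $U'\eta\,\bar\psi\,\omega^{n-2}=0$ for all $\psi$. By duality, the class $\xi=U'\eta\in H^{2,1}(Y)$ is primitive. On the other hand $\xi\bar\xi=0$, because $U'[\eta]=0$. The Hodge--Riemann relations give $\xi=0$. The second equality follows by conjugation.
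\end{proof}

Let $w\neq0$ be a holomorphic one-form on $X_0$ of one of the following two kinds.
\begin{itemize}
\item[(a)] $w\wedge dz_1\wedge dz_2\wedge dz_3\neq0$. We put $I=\{1,2,3\}$.
\item[(b)] $w\wedge dz_k=0$ for some $k\in\{1,2,3\}$. We put $I=\{1,2,3\}\setminus\{k\}$.
\end{itemize}

\begin{prop}\label{prop:forms}
Assume that the system contains the classes $[w+t\,dz_i]$ for $i\in I$ and $t=0,\dots,4$. Let $Y$ be a realization with forms $\eta_i$ as in Proposition \ref{prop:ell}. Then there is a holomorphic one-form $\theta$ on $Y$ such that
\[
\rho[w]=[\theta],\qquad \rho[w,dz_i]=[\theta,\eta_i]\quad(i\in I).
\]
The second set of equations determines $\theta$ uniquely.
\end{prop}

\begin{proof}
In case (b) we may assume $k=3$. The $\eta_i$ are independent at a general point, since $[\eta_1][\eta_2][\eta_3]\neq0$. If $[\psi,\eta_1]=[\psi,\eta_2]=0$, then squaring gives $\psi\wedge\eta_1=\psi\wedge\eta_2=0$, so $\psi=0$. This proves uniqueness.

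Put $G=\rho[w]$, $U_i=\rho[w,dz_i]$ and $F_i=[\eta_i]$, and fix a K\"ahler class $\omega$ on $Y$.

\emph{Step 1: one form for each $i\in I$.} We have $(G+tU_i+t^2F_i)^2=0$ for five values of $t$, hence identically. Thus
\[
G^2=GU_i=U_iF_i=0,\qquad U_i^2=-2GF_i .
\]
By Lemma \ref{lem:div} we can write $U_i=[\theta_i,\eta_i]+U_i'$, where $U_i'$ is annihilated by $\eta_i$ and $\bar\eta_i$. Using \eqref{eq:id} we obtain
\[
0=GU_i[\theta_i,\eta_i]=-2G[\theta_i]F_i,\qquad (U_i')^2=-2\,(G-[\theta_i])F_i .
\]
By the first equation and Lemma \ref{lem:prop}, $[\theta_i]F_i\equiv\lambda_iGF_i$ for some $\lambda_i\geq0$. Since $U_i'F_i=0$, the Hodge index theorem gives $(U_i')^2\omega^{n-2}\leq0$. The second equation now shows that $\lambda_i\leq1$, and that $U_i'\in\R F_i$ if $\lambda_i=1$.

\emph{Step 2: comparison of the $\theta_i$.} Let $i\neq j$ be in $I$, and put $v=GF_iF_jH^{n-3}>0$. The class $[\eta_i,\eta_j]$ annihilates $U_i'$ and $U_j'$. Applying the last identity of \eqref{eq:id} first on $Y$ and then on $X_0$, we find
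\[
[\theta_i,\theta_j]F_iF_jH^{n-3}=U_iU_j[\eta_i,\eta_j]H^{n-3}=2v .
\]
Consequently
\[
0\leq[\theta_i-\theta_j]F_iF_jH^{n-3}=(\lambda_i+\lambda_j-2)\,v .
\]
Hence $\lambda_i=1$ and $U_i'\in\R F_i$ for all $i\in I$. Moreover, by \eqref{eq:van},
\begin{equation}\label{eq:pair}
(\theta_i-\theta_j)\wedge\eta_i\wedge\eta_j=0 .
\end{equation}
In case (b) put $\theta_3=0$. Then $[\theta_i]F_iF_3H^{n-3}=GF_iF_3H^{n-3}=0$ for $i=1,2$. So in both cases \eqref{eq:pair} holds for all $i\neq j$ in $\{1,2,3\}$.

\emph{Step 3: a single form.} By \eqref{eq:pair}, $\theta_i-\theta_j=g_{ij}\eta_i-g_{ji}\eta_j$ with meromorphic coefficients. Summing over the three pairs cyclically shows that $g_{ij}=g_i$ does not depend on $j$. So the meromorphic form
\[
\theta=\theta_i-g_i\eta_i
\]
does not depend on $i$. The two-form $d\theta=-dg_i\wedge\eta_i$ is divisible by three independent one-forms, and therefore vanishes. Let $f_i:Y\to C_i$ be the Stein factorization of $u_i$. Since $dg_i\wedge\eta_i=0$, the form $g_i\eta_i$ is the pull-back of a meromorphic form on $C_i$.

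Suppose that this form has a pole at $c\in C_i$. Then $g_i\eta_i$ has a pole along every component of $f_i^{-1}(c)$. For $j\neq i$, one of these components dominates $C_j$, because $F_iF_j\neq0$. The form $g_j\eta_j$ has no pole along that component. This is impossible, as $g_i\eta_i-g_j\eta_j$ is holomorphic.

Thus $\theta$ is holomorphic, and $[g_i\eta_i,\eta_i]\in f_i^*H^2(C_i,\R)=\R F_i$. For $i\in I$ we now have
\[
U_i=[\theta,\eta_i]+s_iF_i\ \ (s_i\in\R),\qquad [\theta]F_i\equiv GF_i,\qquad G[\theta]F_i=0 .
\]

\emph{Step 4: identification of the classes.} If $G[\theta]\neq0$, Lemma \ref{lem:prop} with $\Pi=G$ gives $GF_1\equiv\mu\, G[\theta]$ for some $\mu$. Then $GF_1F_2\equiv0$, which is false. So $G[\theta]=0$, and $[\theta]$ is proportional to $G$ by the Hodge index theorem. Since $[\theta]F_1\equiv GF_1$, we have $[\theta]=G$. Finally $0=GU_i=s_iGF_i$, so $s_i=0$.
\end{proof}

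\section{Complex multiplication and transcendental classes}\label{sec:cm}

In this section we force two elliptic curves to have complex multiplication by different fields. A class which links them must then be transcendental.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\tau_1=\ii$, $\tau_2=e^{2\pi\ii/3}$ and $E_s=\C/\Z[\tau_s]$. Let $C$ be a smooth projective curve with nonconstant maps to $E_1$ and $E_2$. Take $B=C^3$ and $Z=\PP^{n-3}$. Let $a_j$ and $b_j$ be the pull-backs, through the $j$-th factor, of fixed nonzero one-forms on $E_1$ and $E_2$.

We choose a system large enough for the following:
\begin{itemize}
\item Proposition \ref{prop:ell}, for both maps $B\to E_s^3$;
\item Proposition \ref{prop:fib}, for the two maps $z_1+\tau_sz_2:B\to E_s$;
\item the finitely many uses of Proposition \ref{prop:forms}, case (b), made below.
\end{itemize}
Suppose that a positive multiple of its volume polynomial is attained by nef $\R$-divisors. After a resolution and a cover, we have a realization $Y$ for which $\rho$ takes values in $\mathrm{NS}(Y)_\R$. We also have maps $u_j:Y\to E_1'$ and $v_j:Y\to E_2'$, with forms $\eta_j$ and $\xi_j$ as in Proposition \ref{prop:ell}.

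The classes $[\eta_j]$ and $[\xi_j]$ are proportional. So $u_j$ and $v_j$ have the same Stein factorization $Y\to C_j$, and every holomorphic one-form $\theta$ with $[\theta]\in\R[\eta_j]$ comes from $C_j$. The map $Y\to C_1\times C_2$ is surjective, so it induces an injective morphism of rational Hodge structures on cohomology.

\emph{The curves $E_1'$ and $E_2'$ are isogenous.} Apply Proposition \ref{prop:forms} to $w=b_2$ and the map to $E_1^3$, and then to $w=a_1$ and the map to $E_2^3$. This gives
\[
\rho[a_1,b_2]=[\eta_1,\theta]=[\theta',\xi_2],
\]
where $\theta\neq0$ comes from $C_2$ and $\theta'$ comes from $C_1$. Comparing components in $H^{1,0}(C_1)\otimes H^{0,1}(C_2)$ yields $\eta_1\otimes\bar\theta=\theta'\otimes\bar\xi_2$. Thus $\theta$ is a constant multiple of $\xi_2$. So $\rho[a_1,b_2]$ is the pull-back of a nonzero class in $H^1(E_1',\R)\otimes H^1(E_2',\R)$. As it lies in $\mathrm{NS}(Y)_\R$, the space $H^1(E_1',\Q)\otimes H^1(E_2',\Q)$ contains a nonzero class of type $(1,1)$. Such a class gives an isogeny.

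\emph{The curve $E_s'$ has complex multiplication by $\Q(\tau_s)$.} The two cases are identical, so let $s=1$ and $\tau=\tau_1$. We have $[a_1,\tau a_2]=[\bar\tau a_1,a_2]$. Apply Proposition \ref{prop:forms} to $w=\tau a_2$ and to $w=\bar\tau a_1$, and compare components as above. We obtain $\rho[a_1,\tau a_2]=[\eta_1,\kappa\eta_2]$ for a constant $\kappa$ with $[\kappa\eta_2]=[\eta_2]$, that is, $|\kappa|=1$. The identity
\[
[a_1,\tau a_2]\,[a_1,a_2]=-2\,\mathrm{Re}(\tau)\,[a_1][a_2]
\]
and its analogue on $Y$ give $\mathrm{Re}\,\kappa=\mathrm{Re}\,\tau$. Hence $\kappa\in\{\tau,\bar\tau\}$.

By Proposition \ref{prop:fib}, the class $\rho[a_1+\tau a_2]=[\eta_1+\kappa\eta_2]$ is a multiple of a rational class. The same is then true of the corresponding class on $E_1'\times E_1'$. Its kernel, the line $\eta_1+\kappa\eta_2=0$, is therefore tangent to an elliptic curve in $E_1'\times E_1'$. This means that $\kappa\in\mathrm{End}(E_1')\otimes\Q$.

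Since $\Q(\tau_1)\neq\Q(\tau_2)$, the two assertions contradict each other.
\end{proof}

\begin{rmk}
The classes on blow-ups play an essential role in this method. Consider, for instance, all nef classes on a complex torus. Their intersection numbers are mixed discriminants, and these are realized by nef $\R$-divisors on $E_1^n$, where every real $(1,1)$-class is an $\R$-divisor class.
\end{rmk}

\section{Subtori and the Kodaira problem}\label{sec:tori}

\subsection{Voisin's torus}

We recall the construction of \cite{Voi04}. The polynomial $\chi(t)=t^4+t+1$ has no real roots, and its Galois group is $S_4$. Choose two distinct roots $\lambda_1,\lambda_2$ which are not complex conjugate. They embed $\Z[t]/(\chi)$ as a lattice in $\C^2$. Let $T$ be the quotient torus, and let $\varphi$ be multiplication by $t$.

The four eigenlines of $\varphi^*$ in $H^1(T,\C)$ give a decomposition of $H^2(T,\C)$ into six lines. One of them is $H^{2,0}(T)$, and $\mathrm{Aut}(\C)$ permutes them transitively. So every nonzero rational class has a nonzero $(2,0)$-part. Hence $T$ has no divisors and no nonconstant meromorphic functions, and the same is true of its conjugate $\overline T$.

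Let $x,y:T\times T\to T$ be the projections, and put
\[
\ell_1=x,\qquad \ell_2=y,\qquad \ell_3=y-x,\qquad \ell_4=y-\varphi x .
\]
The planes $L_j=\ell_j^*H^0(T,\Omega^1)$ are pairwise complementary in $W=H^0(T\times T,\Omega^1)$.

\subsection{Reconstruction of the torus}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $B=E^3$ for any elliptic curve $E$, and $Z=T\times T\times\PP^{n-7}$. We start with the system of Proposition \ref{prop:ell} and enlarge it in Steps 1 and 2. Let $Y$ be a realization, replaced by a cover which carries the forms $\eta_i$.

\emph{Step 1: transporting the one-forms.} Let $(e_r)$ be a real basis of $W$. Apply Proposition \ref{prop:forms}, case (a), to the forms $e_r$ and $e_r+e_s$. By uniqueness, the resulting forms satisfy $\theta(e_r+e_s)=\theta(e_r)+\theta(e_s)$. Extend $\theta$ to a real linear map $W\to H^0(Y,\Omega^1)$. Then
\[
\rho[w]=[\theta(w)]\qquad\text{for all }w\in W,
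\]
since both sides are real quadratic in $w$ and agree on the $e_r$ and the $e_r+e_s$. By \eqref{eq:van}, a wedge product of forms $\theta(w)$ and $\eta_i$ vanishes if and only if the corresponding product on $X_0$ does.

In particular, for $w\neq0$ we have $\theta(\ii\,w)=h_w\,\theta(w)$ with $h_w$ meromorphic. If $w,w'$ are independent over $\C$, additivity gives $h_w=h_{w+w'}=h_{w'}$. So $h_w=h$ does not depend on $w$, and $h^2=-1$. Thus $\theta$ is injective, and it is either complex linear or antilinear.

\emph{Step 2: divisors attached to the subtori.} Fix $j\in\{1,\dots,4\}$, $i\in\{1,2\}$ and a basis $w_1,w_2$ of $L_j$. Blow up the fiber over the origin of the submersion $(z_i,\ell_j):X_0\to E\times T$, and let $\Gamma$ be the exceptional divisor. For small $\varepsilon>0$ the classes
\[
a_0=[dz_i]+[w_1]+[w_2],\qquad b_0=a_0-\varepsilon\Gamma
\]
are pull-backs of nef classes on the blow-up of the threefold $E\times T$ at a point. Any product of four of them vanishes, and
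\[
a_0^3=a_0^2b_0=a_0b_0^2\neq0,\qquad b_0^3=\lambda a_0^3\quad\text{with }\lambda<1 .
\]
Adjoin $a_0$ and $b_0$, and put $a=\rho(a_0)$, $b=\rho(b_0)$. The center of the blow-up has dimension $n-3$, so $(H+a_0)^{n-2}\Gamma=0$. By Proposition \ref{prop:cap} with $M=H+a$, the class $a-b$ is that of an effective $\R$-divisor $D_{ij}$.

Apply Lemma \ref{lem:prop} with $\Pi=a^2$, $ab$, $b^2$ in turn, and compute the constants by intersecting with $H^{n-3}$. We get
\begin{equation}\label{eq:cubes}
a^3\equiv a^2b\equiv ab^2,\qquad b^3\equiv\lambda a^3 .
\end{equation}
In particular $a^2D_{ij}\equiv aD_{ij}^2\equiv0$. Let $\omega$ be a K\"ahler class on $Y$. The Hodge index theorem for the form attached to $a\,\omega^{n-3}$ gives $aD_{ij}\omega^{n-2}=0$. Hence every form in $\theta(L_j)$ restricts to zero on the components of $D_{ij}$.

Conversely, let $\psi$ be a holomorphic one-form which restricts to zero on these components. Then $[\psi]a=[\psi]b$, so $[\psi]a^3=[\psi]b^3\equiv\lambda[\psi]a^3$ by \eqref{eq:cubes}. Thus $[\psi]a^3=0$, which means that
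\begin{equation}\label{eq:span}
\psi\wedge\eta_i\wedge\theta(w_1)\wedge\theta(w_2)=0 .
\end{equation}

\emph{Step 3: rationality.} Let $K_j\subseteq H^1(Y,\Q)$ be the kernel of the pull-back to resolutions of all the components of $D_{1j}+D_{2j}$. It is a sub-Hodge structure, and $\theta(L_j)\subseteq K_j^{1,0}$. By \eqref{eq:span} for $i=1$ and $i=2$, the value of a form in $K_j^{1,0}$ at a general point lies in the span of the values of $\theta(L_j)$.

For each $j$ choose two other distinct indices $k,l$, and consider the sub-Hodge structure
\[
V_j=K_j\cap(K_k+K_l).
\]
We claim that $V_j^{1,0}=\theta(L_j)$. The inclusion $\supseteq$ holds because $W=L_k\oplus L_l$. For the converse, write the basis of $L_j$ as $w_s=w_s'+w_s''$ with $w_s'\in L_k$ and $w_s''\in L_l$. Then $(w_s')$ and $(w_s'')$ are bases of $L_k$ and $L_l$. Near a general point of $Y$ there are coordinates beginning with $p=(p_1,p_2)$ and $q=(q_1,q_2)$, where $dp_s=\theta(w_s')$ and $dq_s=\theta(w_s'')$.

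Holomorphic one-forms on $Y$ are closed. So the elements of $K_k^{1,0}$, $K_l^{1,0}$ and $K_j^{1,0}$ are locally differentials of functions of $p$, of $q$ and of $p+q$ respectively. An element of $V_j^{1,0}$ is therefore locally the differential of a function $R(p+q)$ which satisfies
\[
R(p+q)=P(p)+Q(q)
\]
for some holomorphic $P,Q$. Differentiating once in $p$ and once in $q$ shows that $R$ is affine. So the form is a constant linear combination of $\theta(w_1)$ and $\theta(w_2)$ near the point, and hence everywhere. This proves the claim.

\emph{Step 4: the endomorphism.} By the claim, $V_1\cap V_2=0$, and $V_3,V_4\subset V_1\oplus V_2$ are the graphs of isomorphisms of rational Hodge structures $\sigma_3,\sigma_4:V_2\to V_1$. For $w\in H^0(T,\Omega^1)$ they are given by
\[
\sigma_3\,\theta(y^*w)=-\theta(x^*w),\qquad \sigma_4\,\theta(y^*w)=-\theta(x^*\varphi^*w).
\]
The endomorphism $\sigma_4\sigma_3^{-1}$ of $V_1$ thus acts on $V_1^{1,0}$ with eigenvalues $\lambda_1,\lambda_2$ if $\theta$ is linear, and $\bar\lambda_1,\bar\lambda_2$ if $\theta$ is antilinear. It makes $V_1$ a one-dimensional vector space over $\Q[t]/(\chi)$, and these eigenvalues determine the Hodge decomposition. Hence $V_1\cong V_2\cong H^1(T',\Q)$, where $T'=T$ or $\overline T$.

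The inclusion $V_1\oplus V_2\subseteq H^1(Y,\Q)$ gives, through the Albanese map, a holomorphic map $Y\to T'\times T'$. It is surjective, because the forms in a basis of $\theta(W)$ are independent at a general point. A surjective holomorphic image of a projective manifold is Moishezon, and $T'$ is not. So $Y$ is not projective, and neither is the realization which it covers.
\end{proof}

\begin{rmk}
Exact equalities are needed in Section \ref{sec:fib}, for the disjointness of the divisors and for the group configuration, and again in Step 2 above. An approach to Question \ref{ques} along these lines would require stable versions of these steps that are uniform in $Y$.
\end{rmk}

\end{document}
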